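# Global renormalized solutions of the relativistic Vlasov–Maxwell–Boltzmann system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relativistic Vlasov–Maxwell–Boltzmann system with angular cutoff has a global renormalized solution for all initial data of finite relative entropy and finite field energy. The main step is a chain rule for the Vlasov operator when the electromagnetic field is only in $L^2$ and its sources are only in $L^1$. The chain rule holds for all particles slower than light, and a counterexample shows that it fails at every greater speed. It also implies that every bounded finite-energy weak solution of the relativistic Vlasov–Maxwell system is renormalized and Lagrangian.

## 1. Introduction

### 1.1 The system

Let $x\in\Omega$, where $\Omega=\mathbb R^3$ or $\mathbb T^3$. A particle of momentum $p\in\mathbb R^3$ has energy
$$\text{(R)}\quad \mathcal E(p)=\sqrt{1+|p|^2}\qquad\text{or}\qquad \text{(N)}\quad \mathcal E(p)=\tfrac12|p|^2,$$
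and velocity $v=\nabla\mathcal E(p)$. The speed of light is $1$. The set $\mathcal P=\{p:|v(p)|<1\}$ is all of $\mathbb R^3$ in the relativistic case (R), and is the unit ball in the Newtonian case (N).

For a field $F=(E,B)$ put
$$K=E+v\times B,\qquad Du=\partial_tu+\operatorname{div}_x(vu)+\operatorname{div}_p(Ku).$$
Since $v$ is a gradient, $\operatorname{div}_pK=0$. The one-species Vlasov–Maxwell–Boltzmann (VMB) system is
$$
\begin{gathered}
Df=Q(f),\qquad \partial_tE-\nabla\times B=-j,\qquad \partial_tB+\nabla\times E=0,\\
\operatorname{div}E=\rho-1,\qquad \operatorname{div}B=0,\qquad (\rho,j)=\int(1,v)f\,dp .
\end{gathered}\tag{1.1}
$$
Here $Q(f)=Q^+(f)-f\,\nu[f]$, with the usual notation
$$Q^+(f)=\iint f'f'_*\,b\,d\omega\,dp_*,\qquad \nu[f]=\int \bar b(p,p_*)f_*\,dp_*,\qquad \bar b=\int_{\mathbb S^2}b\,d\omega .$$
In case (N), $b$ is the classical collision kernel. In case (R), it is the Møller velocity times the cross-section $\sigma(\mathsf g,\vartheta)$, where $\mathsf g^2=2(\mathcal E\mathcal E_*-p\cdot p_*-1)$; see [GuS].

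Let $\mathfrak m$ be the image of $b\,d\omega\,dp_*dp$ on the quadruples $(p,p_*,p',p_*')$. We use only the following classical facts. The measure $\mathfrak m$ is carried by $\{\mathcal E+\mathcal E_*=\mathcal E'+\mathcal E'_*\}$. It is invariant under exchanging starred with unstarred variables, and under exchanging primed with unprimed variables.

We make a cutoff assumption of DiPerna–Lions type.

**(H)** For each $r>0$, the function $b_r(p_*)=\int_{|p|\le r}\bar b(p,p_*)\,dp$ is locally bounded, and $b_r=o(\mathcal E)$ at infinity.

This includes hard spheres in both cases. In case (R) it holds whenever $\int\sigma\,d\omega\le C(\mathsf g^{a}+\mathsf g^{-a'})$ with $0\le a<2$ and $0\le a'<3$.

Let $M=e^{-\mathcal E}/\int e^{-\mathcal E}dp$ and $\ell(y,z)=(y-z)\log(y/z)$. Define
$$\mathcal H(f,F)=\iint\Big(f\log\frac fM-f+M\Big)dx\,dp+\frac12\int|F|^2dx,\qquad d[f]=\iint \ell(f'f_*',ff_*)\,b\,d\omega\,dp_* .$$

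**Definition.** Let $f\ge0$, with $\mathcal H(f,F)$ bounded in time. The pair $(f,F)$ is a *renormalized solution* with datum $(f_0,F_0)$ if the following hold.

- Maxwell's equations in (1.1) hold in distributions, with datum $F_0$.
- The functions $\nu[f]$, $Q^+(f)/(1+f)$ and $Q(f)/\sqrt{1+f}$ are locally integrable on $[0,\infty)\times\Omega\times\mathbb R^3$.
- For every $\beta\in C^1([0,\infty))$ with $\sqrt{1+z}\,|\beta'(z)|$ bounded, in distributions,
$$D\beta(f)=\beta'(f)Q(f),\qquad \beta(f)|_{t=0}=\beta(f_0).\tag{1.2}$$

### 1.2 Previous results

Global classical solutions of VMB are known in perturbative regimes: near equilibrium by Guo [Gu] and, in case (R), Guo–Strain [GuS], and near vacuum by Cao–Li [CL]. The diffusion limits of Chen–Yang–Zhong [CYZ] and Liu–Xu–Zhou [LXZ] also assume small smooth data. After rescaling time and the fields, the system of [CYZ] is (1.1) in case (N), with the hard-sphere kernel divided by $\varepsilon$.

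For large data, DiPerna and Lions constructed renormalized solutions of the Boltzmann equation [DL1] and weak solutions of the Vlasov–Maxwell system [DL2]. The relativistic Boltzmann equation without fields is treated in [DE].

The two theories have not been combined for cutoff kernels. Lions [Li] obtained renormalized solutions for Vlasov–Poisson–Boltzmann, but only a measure-valued notion for VMB. Arsénio and Saint-Raymond obtained solutions with a defect measure for non-cutoff kernels [AS1]. Their monograph [AS2] states that existence is open for general kernels, including hard spheres, and its large-data fluid limits are conditional on it.

The obstacle is the chain rule for $D$. The general theory requires a Sobolev or $BV$ vector field [DL3, Am], or $H^{3/4}$ regularity for certain kinetic flows [CJ]. Here $F$ is only in $L^2$. There are two earlier partial results.

- Jabin and Masmoudi [JM] proposed to attack the existence problem through relativistic kinematics. As a first step, they proved uniqueness of the flow for *source-free* fields with data in $L^1\cap L^2$.
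- Bardos, Besse and Nguyen [BBN] proved renormalization for the relativistic Vlasov–Maxwell system if $f$ and $F$ have $s$ and $s'$ fractional derivatives, with $ss'+s'+3s>1$. The endpoint is treated in [NT]. See also [Re] on conservation laws for a particular construction of weak solutions.

### 1.3 New results

**Theorem 1 (existence).** Assume (H). Let $f_0\ge0$ and $F_0$ satisfy $\mathcal H(f_0,F_0)<\infty$, $\operatorname{div}E_0=\int f_0\,dp-1$ and $\operatorname{div}B_0=0$.

(a) In case (R), system (1.1) has a global renormalized solution with $f\in C([0,\infty);L^1_{\rm loc})$. For a.e. $t$,
$$\mathcal H(f(t),F(t))+\frac14\int_0^t\!\!\iint d[f]\,dx\,dp\,ds\le\mathcal H(f_0,F_0).\tag{1.3}$$

(b) In case (R), every sequence of renormalized solutions satisfying (1.3) with bounded right side has a subsequence converging weakly to a renormalized solution.

(c) In case (N), statement (a) holds with (1.2) and the time continuity restricted to $|v|<1$. The relaxed equations (4.7) and (4.10) below hold for all velocities.

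**Theorem 2 (chain rule below the speed of light).** Let $O\subset\mathbb R^3$ be open, and suppose that on $(0,T)\times O$
$$E,B\in L^2,\qquad \partial_tE-\nabla\times B,\ \ \partial_tB+\nabla\times E,\ \ \operatorname{div}E,\ \ \operatorname{div}B\ \in L^1.\tag{1.4}$$
Let $u$ be bounded and $h$ locally integrable on $[0,T)\times O\times\mathcal P$. Suppose that $Du=h$ there, with initial datum $u_0$. Then $u\in C([0,T);L^1_{\rm loc}(O\times\mathcal P))$, and for every $\beta\in C^1(\mathbb R)$,
$$D\beta(u)=\beta'(u)h,\qquad \beta(u)|_{t=0}=\beta(u_0).$$

**Corollary 3.** Let $(f,F)$ be any weak solution of the relativistic Vlasov–Maxwell system ($Q=0$, $\operatorname{div}E=\rho$) on $[0,\infty)\times\mathbb R^6$, with $0\le f\in L^\infty$ and bounded energy $\iint\mathcal Ef+\frac12\int|F|^2$. Then:

- $f\in C([0,\infty);L^1)$;
- $D\beta(f)=0$ and $\iint\beta(f(t))$ is constant, for every $\beta\in C^1$ with $\beta(0)=0$;
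- $f(t)\,dz=(\Phi_t)_\#(f_0\,dz)$ for a Borel map $\Phi$ such that, for $f_0\,dz$-a.e. $z$, the path $t\mapsto\Phi_t(z)$ is an integral curve of $(v,K)$ starting at $z$.

**Theorem 4 (the speed of light is the threshold).** In case (N), let $V$ be any open set of velocities meeting $\{|v|>1\}$. There are a Maxwell field $F\in L^\infty_tL^2_{{\rm loc},x}$, with zero charge and with current in $L^q_{\rm loc}$ for $1\le q<16/15$, and a bounded solution of $Du=0$ with the following properties. The solution has a smooth initial datum and compact support in $[0,1]\times\mathbb R^3\times V$, and $\|u(t)\|_{L^2}$ jumps down at a time in $(0,1)$. In particular $D(u^2)\ne0$.

Theorem 1 settles the existence problem for the relativistic system. For the Newtonian system, we do not decide whether solutions renormalized at all velocities exist. Theorem 4 shows that they cannot be obtained from a chain rule based on (1.4) alone. We do not treat fluid limits here.

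### 1.4 Method and quoted tools

For $|v|<1$, the operator $\Delta-(v\cdot\nabla)^2$ is elliptic. This lets us write $K$ as a Coulomb-type term plus the free-transport derivative of a function $g$ that is $H^1$ in $x$. It is a form of the nonresonance used in [GlS, BGP, JM].

The new step is to compare two trajectories through the corrected momentum difference
$$P_2-P_1-g(t,X_2,P_1)+g(t,X_1,P_1).$$
Apart from the Coulomb-type term, every coefficient in its equation is a product of two $L^2$ functions. We then use the logarithmic functional of [CD], the weak-$L^1$ interpolation of [BC], and unequal weights on position and momentum as in [BBC]. Measures on trajectories are used as in [Am, ACF]. Section 4 follows the double renormalization strategy of [Li].

We quote two tools.

**Superposition principle** [AC, §3]. Let $(\mu_t)_{t\in[0,T]}$ be narrowly continuous probability measures on $\mathbb R^d$ or on a torus. Suppose that $\partial_t\mu+\operatorname{div}(\mathbf c\mu)=0$ for a Borel field with $\iint|\mathbf c|/(1+|z|)\,d\mu_t\,dt<\infty$. Then there is a random integral curve of $\mathbf c$ whose law at each time $t$ is $\mu_t$.

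**Maximal inequalities** [Gr, CD]. The Hardy–Littlewood operator $\mathcal M$ is bounded on $L^2$ and of weak type $(1,1)$. Sobolev functions, also with values in a Hilbert space, satisfy
$$|g(x)-g(y)|\le C|x-y|\big(\mathcal M|\nabla g|(x)+\mathcal M|\nabla g|(y)\big)$$
outside a null set. The maximal truncation of a Calderón–Zygmund convolution operator is of weak type $(1,1)$. Its norm is at most a constant times the sum of the size, smoothness and cancellation constants of the kernel.

## 2. Uniqueness of trajectories

In this section $x$ and $p$ each range over a flat three-dimensional torus with normalized measure. We identify functions with their periodic extensions. We assume that $v(p)$ is a smooth periodic gradient with $\sup|v|<1$, and that (1.4) holds on $(0,T)\times\mathbb T^3$. Put $\mathcal T=\partial_t+v(p)\cdot\nabla_x$, and recall that $H^3_p\subset C^1_p$.

**Lemma 5.** We can write $K=\mathcal Tg+\tilde K$, where
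$$g,\nabla_xg\in L^2_{t,x}(H^3_p),\qquad \tilde K,\ \partial_tg\in L^1_{t,x}(C^1_p).$$
Moreover, there are nonnegative functions $m\in L^1(0,T)$, $U_0(t,x)$ and $U_1(t,x)$, with
$$\|U_0(t)\|_{L^{4/3}}\le1,\qquad |\{U_1(t)>s\}|\le 1/s\quad(s>0),$$
such that
$$|\tilde K(t,x,p)-\tilde K(t,y,p)|\le m(t)\min\Big\{U_0(t,x)+U_0(t,y),\ |x-y|\big(U_1(t,x)+U_1(t,y)\big)\Big\}.\tag{2.1}$$
This holds for all $p$, whenever $(t,x)$ and $(t,y)$ lie outside a fixed null set.

*Proof.* Put $\mathcal AF=(\nabla\times B,-\nabla\times E)$, $J=\partial_tF-\mathcal AF$ and $\varrho=(\operatorname{div}E,\operatorname{div}B)$. Then $J,\varrho\in L^1$ and $\mathcal A^2F=\Delta F-\nabla\varrho$. Apply $\mathcal A-v\cdot\nabla$ to the identity $\mathcal TF=(\mathcal A+v\cdot\nabla)F+J$. This gives
$$\Delta_vF=\mathcal T(\mathcal A-v\cdot\nabla)F+\nabla\varrho-(\mathcal A-v\cdot\nabla)J,\qquad \Delta_v:=\Delta_x-(v\cdot\nabla_x)^2 .\tag{2.2}$$
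The operator $\Delta_v$ has the fundamental solution
$$G_v(x)=-\frac1{4\pi}\big((1-|v|^2)|x|^2+(v\cdot x)^2\big)^{-1/2}.$$
Let $N_p=\chi G_{v(p)}$, where $\chi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. Then $\Delta_vN_p=\delta_0-R_p$, with $R$ smooth in $(x,p)$ and supported in $|x|\le1$.

Convolve (2.2) with $N_p$ in $x$, and apply the matrix $\Pi_p(E,B)=E+v\times B$. We obtain $K=\mathcal Tg+\tilde K$ with
$$g=\Pi_p\,N_p*(\mathcal A-v\cdot\nabla)F,\qquad \tilde K=\Pi_p\Big(N_p*\big(\nabla\varrho-(\mathcal A-v\cdot\nabla)J\big)+R_p*F\Big).$$

The Fourier transform in $x$ of each $\partial_p^\alpha G_{v(p)}$ is $O(|\xi|^{-2})$. Hence that of $\partial_p^\alpha N_p$ is $O((1+|\xi|)^{-2})$, uniformly in $p$. This gives the bounds on $g$ and $\nabla_xg$.

Put $\bar\mu=|J|+|\varrho|+|F|$. Then
$$\|\tilde K(t,x,\cdot)\|_{C^1_p}\le C\big(|\cdot|^{-2}1_{B_1}\big)*\bar\mu\,(t,x).$$
The right side has $L^{4/3}_x$ norm at most $C\|\bar\mu(t)\|_1$. This gives the first bound in (2.1), with $m(t)=C\|\bar\mu(t)\|_1$. It also gives the bounds on $\tilde K$ and on $\partial_tg=K-\tilde K-v\cdot\nabla_xg$.

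It remains to prove the second bound in (2.1). The term $\Pi_pR_p*F$ is Lipschitz in $x$, with constant $C\|F(t)\|_1$. The rest of $\tilde K$ is a finite sum of terms $\kappa(\cdot,p)*\mu$ with $|\mu|\le\bar\mu$. Each kernel $\kappa$ is smooth for $x\neq0$, supported in $B_1$, and homogeneous of degree $-2$ in $B_{1/2}$.

Expand $\kappa$ in a Fourier series in $p$. Its coefficients $\kappa_l$ have the same three properties. They satisfy $|\nabla^i\kappa_l|\le c_l|x|^{-2-i}$ for $i\le2$, with $c_l$ rapidly decreasing. By homogeneity, $\nabla\kappa_l$ has mean zero on small spheres, so it is a Calderón–Zygmund kernel with constants $O(c_l)$. Let $S_l^*$ be its maximal truncated operator.

Put $r=|x-y|$, and split the integral
$$\int\big(\kappa_l(y-w)-\kappa_l(x-w)\big)\mu(w)\,dw$$
at $|x-w|=2r$. The inner part is at most $Cc_lr(\mathcal M\mu(x)+\mathcal M\mu(y))$. By Taylor's formula, the outer part is at most
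$$rS_l^*\mu(x)+Cc_lr^2\int_{|x-w|>2r}\frac{|\mu(w)|}{|x-w|^4}\,dw\le r\big(S_l^*\mu(x)+Cc_l\mathcal M\mu(x)\big).$$
The function $V_l=S_l^*\mu+Cc_l\mathcal M\mu$ satisfies $|\{V_l>s\}|\le Cc_l\|\mu\|_1/s$. Splitting $s$ in proportion to the numbers $c_l^{1/2}$ gives
$$\Big|\Big\{\sum_lV_l>s\Big\}\Big|\le C\Big(\sum_lc_l^{1/2}\Big)^2\frac{\|\mu\|_1}s .$$
Summing over the finitely many terms and dividing by $m(t)$, with its constant enlarged, defines $U_1$. ∎

**Lemma 6.** Fix $t_0\in[0,T]$. Let $I\ni t_0$ be a random closed subinterval of $[0,T]$. Let $\gamma_1,\gamma_2:I\to\mathbb T^6$ be random integral curves of $(v,K)$ with $\gamma_1(t_0)=\gamma_2(t_0)$. Suppose that
$$\mathbb P\big(t\in I,\ \gamma_i(t)\in S\big)\le C_0|S|\tag{2.3}$$
for $i=1,2$, a.e. $t$, and all Borel sets $S$. Then $\gamma_1=\gamma_2$ almost surely.

*Proof.* Lift the curves to $(X_i,P_i)\in\mathbb R^6$, with the same value at $t_0$. For a function $\phi(t,x,p)$, write
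$$[\phi]=\phi(t,X_2,P_1)-\phi(t,X_1,P_1).$$
The law of the mixed point $(X_2,P_1)$ may be singular. This causes no difficulty, because the identities and bounds of Lemma 5 hold for a.e. $(t,x)$ and *every* $p$.

We first claim that, almost surely, $[g]$ agrees a.e. on $I$ with an absolutely continuous function that vanishes at $t_0$ and has derivative
$$[\mathcal Tg]+\big(v(P_2)-v(P_1)\big)\cdot\nabla_xg(t,X_2,P_1)+K(t,X_1,P_1)\cdot[\nabla_pg].\tag{2.4}$$
A mollification $g^\epsilon$ in $x$ belongs to $W^{1,1}_t(C^1_{x,p})$, so the claim for $g^\epsilon$ is the ordinary chain rule. As $\epsilon\to0$, $\partial_tg^\epsilon$ converges in $L^1_{t,x}(C_p)$, while $g^\epsilon$ and $\nabla_{x,p}g^\epsilon$ converge in $L^2_{t,x}(C_p)$. Also $|K|\le2|F|\in L^2_{t,x}$. By (2.3), both $[g^\epsilon]$ and its derivative therefore converge in $L^1(1_I\,dt\,d\mathbb P)$. This proves the claim.

Using this representative, set
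$$Z=X_2-X_1,\qquad W=P_2-P_1-[g].$$
Both vanish at $t_0$. Since $[\mathcal Tg]=[K]-[\tilde K]$, formula (2.4) gives
$$
\begin{aligned}
\dot Z={}&v(P_2)-v(P_1),\\
\dot W={}&[\tilde K]+K(t,X_2,P_2)-K(t,X_2,P_1)\\
&-\big(v(P_2)-v(P_1)\big)\cdot\nabla_xg(t,X_2,P_1)-K(t,X_1,P_1)\cdot[\nabla_pg].
\end{aligned}
$$
The spatial increment $[K]$ of the rough field has cancelled.

Let $a=1+|F|+\mathcal M\|\nabla_xg\|_{H^3_p}\in L^2_{t,x}$ and $\alpha=a(t,X_1)+a(t,X_2)$. By (2.3), $\mathbb E\int_I\alpha^2dt<\infty$. We have
$$|[g]|+|[\nabla_pg]|\le C\alpha|Z|,\qquad |P_2-P_1|\le|W|+C\alpha|Z|.$$
Consequently
$$|\dot Z|\le C(|W|+\alpha|Z|),\qquad |\dot W|\le C\alpha^2(|Z|+|W|)+|[\tilde K]|.$$

For $0<\delta<1\le\lambda$, put $\mathcal N=\delta+\lambda|Z|+|W|$, and write $\bar U_i=U_i(t,X_1)+U_i(t,X_2)$. By (2.1),
$$\frac{|\dot{\mathcal N}|}{\mathcal N}\le C(\lambda+\alpha^2)+m(t)\min\Big\{\frac{\bar U_0}\delta,\frac{\bar U_1}\lambda\Big\}.$$
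By (2.3) and the layer-cake formula, the expectation of this minimum on the event $\{t\in I\}$ is at most
$$1+C\int_1^{\delta^{-4}}\frac{ds}{\lambda s}+C\int_{\delta^{-4}}^\infty(\delta s)^{-4/3}ds\le C+\frac C\lambda\log\frac1\delta .$$
For small $\delta$, choose $\lambda=\sqrt{\log(1/\delta)}$. Integrating in time gives
$$\mathbb E\sup_I\log(\mathcal N/\delta)\le C\sqrt{\log(1/\delta)}.$$
Hence, for each $r>0$,
$$\mathbb P\Big(\sup_I(|Z|+|W|)>r\Big)\le \frac{C\sqrt{\log(1/\delta)}}{\log(1+r/\delta)}\longrightarrow0\qquad(\delta\to0).$$
So $Z=W=0$ almost surely, and then $P_1=P_2$. ∎

## 3. The chain rule

### Proof of Theorem 2

**Localization.** Take $\chi\in C_c^\infty(O\times\mathcal P)$ and decrease $T$ slightly. Then
$$D(\chi u)=\chi h+u\,(v\cdot\nabla_x\chi+K\cdot\nabla_p\chi)\in L^1.$$
Multiply $F$ by a cutoff in $x$, which preserves (1.4). Replace $v$ by $\phi(\mathcal E)\nabla\mathcal E$, where $0\le\phi\le1$ and $\phi(\mathcal E)\in C_c^\infty(\mathcal P)$. This is still a gradient, and its supremum norm is less than $1$.

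Choose both cutoffs equal to $1$ on $\operatorname{supp}\chi$, and periodize with a large period. The conclusions of the theorem are local. It therefore suffices to work in the setting of Section 2, with $h\in L^1$. We may also assume that $|u|\le1/2$, and that $u$ is weak-$*$ continuous on $[0,T]$ with $u(0)=u_0$.

**Removing the source term.** Write $z=(x,p)$, and add a variable $y\in\mathbb R/2\pi\mathbb Z$ with normalized measure. Set
$$\mu=1+u\cos y,\qquad c=-\frac{h\sin y}{1+u\cos y}.$$
Then $\mu(t)$ is a probability density and $D\mu+\partial_y(c\mu)=0$. The superposition principle gives a random integral curve $(Z_t,Y_t)$ of $(v,K,c)$ with law $\mu(t)$ at time $t$. In particular, $Z$ is an integral curve of $(v,K)$, and each $Z_t$ is uniformly distributed.

Fix $t$. Apply Lemma 6 to two copies of $Z$ that share the value $Z_t$ and are conditionally independent given it. The copies coincide, so the whole curve $Z$ is almost surely a function of $Z_t$. Conditioning on $Z$ is thus the same as conditioning on $Z_t$. The conditional density of $Y_t$ is $\mu(t,Z_t,\cdot)$, so
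$$\mathbb E[\cos Y_t\mid Z]=\tfrac12u(t,Z_t),\qquad \mathbb E[-c(t,Z_t,Y_t)\sin Y_t\mid Z]=\tfrac12h(t,Z_t).$$
The first identity holds for every $t$, and the second for a.e. $t$.

Condition the identity $\cos Y_t=\cos Y_0-\int_0^tc\sin Y_s\,ds$ on $Z$. For each $t$, almost surely,
$$u(t,Z_t)=w_t:=u_0(Z_0)+\int_0^th(s,Z_s)\,ds .$$

**Conclusion.** Let $\varphi$ be a test function vanishing at $t=T$. The function $t\mapsto\beta(w_t)\varphi(t,Z_t)$ is absolutely continuous. Integrate its derivative and take expectations. Since $Z_t$ is uniform,
$$\int\beta(u_0)\varphi(0)\,dz+\iint\Big(\beta(u)\,(\partial_t+v\cdot\nabla_x+K\cdot\nabla_p)\varphi+\beta'(u)h\varphi\Big)dz\,dt=0.$$
This is the chain rule. Finally, $\|u(t)\|_2^2=\mathbb E\,w_t^2$ is continuous in $t$, so the weak continuity of $u$ is strong. ∎

### Proof of Corollary 3

Since $\rho,j\in L^\infty_tL^1_x$, Theorem 2 gives $D\beta(f)=0$ and $f\in C_tL^1_{\rm loc}$. Splitting at $|p|=R$ and optimizing in $R$ gives
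$$\int \frac f{1+|p|}\,dp\le C\Big(\int\mathcal Ef\,dp\Big)^{1/2}\in L^\infty_tL^2_x.$$
So $|(v,K)|f/(1+|z|)$ is integrable on finite time intervals. Testing with cutoffs $\chi(z/R)$ now shows that $\iint\beta(f)$ is conserved when $\beta(0)=0$. Conservation of mass upgrades the continuity to $L^1$.

If $f\not\equiv0$, normalize its mass and apply the superposition principle on $[0,T]$. Take two copies of the random curve that share their initial point and are conditionally independent given it. Stop both when one of them leaves $B_R$. After the localization above, (2.3) holds because $f$ is bounded. By Lemma 6 the copies agree up to the stopping time.

Letting $R\to\infty$ shows that the curve is a function $\Phi$ of its initial point. The same argument shows that the maps obtained for different $T$ agree. ∎

## 4. Proof of Theorem 1

Steps 1–5 apply to both (R) and (N). Theorem 2 is used only in Step 6.

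### Step 1. Approximate solutions

Let $\theta_R$ be the indicator function of
$$\{\mathcal E+\mathcal E_*\le R,\ \ \bar b(p,p_*)\le R,\ \ \bar b(p',p_*')\le R\}.$$
It has the symmetries of $\mathfrak m$, and $\theta_R\uparrow1$ $\mathfrak m$-a.e. The measure $\theta_R\mathfrak m$ is finite, and its one-particle marginals have bounded densities.

For $f\ge0$ put
$$\Theta_n=\frac{\theta_n}{1+(f+f_*+f'+f_*')/n},\qquad Q_n(f)=\iint\Theta_n\,(f'f_*'-ff_*)\,b\,d\omega\,dp_*=:Q_n^+-f\nu_n .$$
For general $f$, put $Q_n(f)=Q_n(f_+)$. The integrand is a globally Lipschitz function of the four values of $f$. Hence $Q_n$ is globally Lipschitz on $L^1$ and on $L^\infty$. It vanishes for large $|p|$, and $Q_n(f)\ge-C_nf_+$.

Let $\Omega_n=\Omega$ if $\Omega=\mathbb T^3$. Otherwise let $\Omega_n$ be the torus $[-n,n)^3$, and restrict the data to it. Let $\eta_n(x)$ be even mollifiers, and put $f_0^n=\min\{\max\{f_0,M/n\},nM\}$. On $[0,n]\times\Omega_n$ we solve
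$$D_nf=Q_n(f),\qquad \partial_tE-\nabla\times B=-\eta_n*j,\qquad \partial_tB+\nabla\times E=0,\tag{4.1}$$
with data $(f_0^n,F_0)$. Here $D_n$ is the operator $D$ for the field $\eta_n*F$.

Given $F\in C([0,n];L^2)$, the flow of $D_n$ preserves volume and changes $|p|$ at a bounded rate. Picard iteration along this flow solves the first equation in $C_tL^1\cap L^\infty$. The properties of $Q_n$ give
$$c\,e^{-C|p|^2}\le f\le Ce^{-|p|},$$
with positive constants depending only on $n$ and $\|F\|$. Let $\mathcal S(F)$ be the resulting solution of the last two equations of (4.1). We check the hypotheses of Schaefer's fixed point theorem.

- *Continuity.* Convergence of the fields gives locally uniform convergence of the flows. Gronwall's lemma then gives convergence of $f$ in $C_tL^1$, and the uniform decay gives convergence of $j$.
- *Compactness.* On bounded sets, $\mathcal S(F)$ minus the free evolution of $F_0$ is bounded in $W^{1,\infty}_tH^1(\Omega_n)$.
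- *A priori bound.* If $F=\tau\mathcal S(F)$ with $0\le\tau\le1$, then $\tau\iint\mathcal Ef+\frac12\|F\|_2^2$ is constant in time.

Thus (4.1) has a solution $(f_n,F_n)$. The two-sided bound on $f_n$ justifies the $H$-theorem. The truncation of $f_0$ does not increase the relative entropy. So, with integrals over $\Omega_n$,
$$\mathcal H(f_n(t),F_n(t))+\frac14\int_0^t\!\!\iint d_n\le\mathcal H(f_0,F_0),\qquad d_n=\iint\Theta_n\,\ell(f_n'f_{n*}',f_nf_{n*})\,b\,d\omega\,dp_* .\tag{4.2}$$
Also $\partial_t\rho_n+\operatorname{div}j_n=0$.

### Step 2. Weak compactness

We pass to subsequences without comment. Use the inequality $zy\le z\log z-z+e^y$ with $z=f_n/M$ and $y=(1+\mathcal E)/2$. For each bounded $S\subset\Omega$ and large $n$, (4.2) gives
$$\sup_{t}\iint_{S\times\mathbb R^3}f_n\,(1+\mathcal E+\log_+f_n)\,dx\,dp\le C_S.\tag{4.3}$$
Hence $f_n\rightharpoonup f$ weakly in $L^1(\mathcal C\times\mathbb R^3)$ for each compact set $\mathcal C$ of points $(t,x)$. Also $F_n\rightharpoonup F$ weakly in $L^2_{\rm loc}$, with $F\in L^\infty_tL^2_x$.

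Since $|v|=o(\mathcal E)$, we have $(\rho_n,j_n)\rightharpoonup(\rho,j)$. The two evolution equations for $F$ and the continuity equation pass to the limit, with their initial data. They propagate the two divergence constraints. So $F$ solves Maxwell's equations, and (1.4) holds on bounded sets.

Fix $\mathcal C$ and $r$, and let $d\mathfrak n=1_{\mathcal C}1_{|p|\le r}\,dt\,dx\,d\mathfrak m$. We claim that
$$\lim_{R\to\infty}\limsup_n\int(1-\theta_R)f_{n*}\,d\mathfrak n=0,\qquad \lim_{n}\int(1-\Theta_n)f_{n*}\,d\mathfrak n=0.\tag{4.4}$$
The $p_*$-marginal of $1_{|p|\le r}\mathfrak m$ has density $b_r$, and (H) gives $b_r\le\epsilon\mathcal E+C_\epsilon$ for every $\epsilon>0$. By (4.3), the region where $f_{n*}>\Lambda$ or $|p_*|>\Lambda$ therefore contributes uniformly little when $\Lambda$ is large.

The remaining integrands are bounded by $\Lambda$ and supported in a fixed set of finite measure. On this set, $\theta_R\to1$ and $\Theta_n\to1$ in measure. The latter holds because $f_n+f_{n*}+f_n'+f_{n*}'$ is bounded in $L^1(1_{\mathcal C}\theta_R\,dt\,dx\,d\mathfrak m)$ for each $R$. This proves (4.4). The same splitting shows that the functions $\nu_n\le\nu[f_n]$ are locally equi-integrable.

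Put $\beta_k(z)=z/(1+z/k)$. Then $\beta_k'\uparrow1$ and $z\beta_k'\le\beta_k\le\min\{z,k\}$. We have
$$D_n\beta_k(f_n)=\beta_k'(f_n)Q_n^+-f_n\beta_k'(f_n)\nu_n .$$
For $\Lambda>1$, the elementary inequality $y\le\Lambda z+\ell(y,z)/\log\Lambda$ gives
$$\beta_k'(f_n)Q_n^+\le\Lambda\, f_n\beta_k'(f_n)\,\nu_n+d_n/\log\Lambda .\tag{4.5}$$
For fixed $k$, the left side is thus locally equi-integrable. Define the weak limits
$$\beta_k(f_n)\rightharpoonup u_k,\qquad f_n\beta_k'(f_n)\rightharpoonup w_k,\qquad \beta_k'(f_n)Q_n^+\rightharpoonup G_k .$$
All three increase with $k$, and $w_k\le u_k\le\min\{f,k\}$. By (4.3), $u_k$ and $w_k$ tend to $f$ in $L^\infty_tL^1(S\times\mathbb R^3)$.

### Step 3. Velocity averages

We include a proof of the form of the averaging lemma of [DL2] that we need. Fix $k$, and let $y_n=\chi\beta_k(f_n)$, where $\chi(t,x,p)$ is a smooth cutoff with compact support in $\{t>0\}$. Then
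$$(\partial_t+v\cdot\nabla_x)y_n=h_n+\operatorname{div}_pS_n,$$
with $h_n$ bounded in $L^1$ and $y_n,S_n$ bounded in $L^2$.

Let $\lambda(\xi)=\Lambda+|\xi|^{1/2}$ with $\Lambda\ge1$. Let $\mathcal R$ be the Fourier multiplier in $(t,x)$ with symbol $\mathsf r=(\lambda+i\tau+iv\cdot\xi)^{-1}$. Then
$$y_n=\mathcal R\big(\lambda(D_x)y_n+\operatorname{div}_pS_n\big)+\mathcal Rh_n.$$
Since $e^{-s|D_x|^{1/2}}$ is a contraction on $L^1$, we have $\|\mathcal Rh_n\|_1\le C/\Lambda$.

For $\psi\in C_c^\infty(\mathbb R^3_p)$, consider the bounded function
$$(\tau,\xi)\mapsto\|\psi\lambda\mathsf r\|_{L^2_p}+\|\nabla_p(\psi\mathsf r)\|_{L^2_p}.$$
For $|\xi|\ge1$, the change of variables $p\mapsto v$ bounds it by
$$C\big((\lambda/|\xi|)^{1/2}+(|\xi|/\lambda^3)^{1/2}\big)\le C_\Lambda|\xi|^{-1/4}.$$
For bounded $\xi$, it tends to zero as $|\tau|\to\infty$. So $\int y_n\psi\,dp$ is the sum of a sequence precompact in $L^2_{\rm loc}$ and a remainder of size $O(1/\Lambda)$ in $L^1$. Since $\Lambda$ is arbitrary and $\beta_k\le k$,
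$$\int\beta_k(f_n)\psi\,dp\to\int u_k\psi\,dp\qquad\text{in }L^2(\mathcal C).$$

By (4.3), it follows that $\int f_n\psi\,dp\to\int f\psi\,dp$ and $\rho_n\to\rho$ in $L^1(\mathcal C)$. Let $\Psi(t,x,p,p_*)$ be bounded and compactly supported. Approximate it, boundedly and in measure, by finite sums of smooth tensor products. Equi-integrability then gives
$$\int\Psi f_{n*}\,dp_*\to\int\Psi f_*\,dp_*\qquad\text{in }L^1(dt\,dx\,dp).\tag{4.6}$$
Taking $\Psi=1_{\mathcal C}\int\theta_Rb\,d\omega$ and using (4.4), we get $\nu_n\to\nu[f]$ in $L^1_{\rm loc}$.

We can now pass to the limit in the equation for $\beta_k(f_n)$. In the force term, the weakly convergent fields multiply strongly convergent averages. We obtain
$$Du_k=G_k-w_k\,\nu[f],\qquad u_k|_{t=0}=\beta_k(f_0).\tag{4.7}$$

Let $\bar d\in L^1_{\rm loc}$ be the absolutely continuous part of a weak-$*$ limit of the measures $d_n/\log2$. A function bounded above by a measure is bounded above by its absolutely continuous part. So (4.5) with $\Lambda=2$ gives, for every $k$,
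$$0\le G_k\le2w_k\,\nu[f]+\bar d .\tag{4.8}$$

### Step 4. Quadratic terms and the entropy inequality

Fix $\epsilon,R>0$. We claim that, weakly in $L^1(1_{\mathcal C}\theta_R\,dt\,dx\,d\mathfrak m)$,
$$\frac{\Theta_nf_nf_{n*}}{1+\epsilon\rho_n}\rightharpoonup\frac{ff_*}{1+\epsilon\rho},\qquad \frac{\Theta_nf_n'f_{n*}'}{1+\epsilon\rho_n}\rightharpoonup\frac{f'f_*'}{1+\epsilon\rho}.\tag{4.9}$$
By symmetry, it suffices to prove the first statement. We have
$$\int\frac{f_nf_{n*}}{1+\epsilon\rho_n}1_{f_n>\Lambda}\,\theta_R\,d\mathfrak m\le\frac R\epsilon\int f_n1_{f_n>\Lambda}\,dp,$$
and the same bound holds with $1_{f_{n*}>\Lambda}$ on the left. The sequence is therefore equi-integrable, and the factor $\Theta_n$ can be dropped.

Testing against a bounded function then gives an integral of the form
$$\iiint f_n\,\frac{\int\Psi f_{n*}\,dp_*}{1+\epsilon\rho_n}\,dt\,dx\,dp,$$
with $\Psi$ as in (4.6). The fraction is uniformly bounded and converges in measure, while $f_n$ converges weakly in $L^1$. This proves (4.9).

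The function $\ell$ is nonnegative, convex, lower semicontinuous and homogeneous of degree one. Integrate (4.2) against a nonnegative test function of $t$, and restrict $x$ to a bounded set. Insert the factor $\theta_R/(1+\epsilon\rho_n)\le1$ in the dissipation. Pass to the limit using (4.9) and weak lower semicontinuity. Removing the restrictions by monotone convergence gives (1.3).

### Step 5. Identification of the gain term

We show that, as $k\to\infty$,
$$u_k\uparrow f,\qquad w_k\uparrow f,\qquad G_k\uparrow Q^+(f)\qquad\text{a.e.}\tag{4.10}$$
Only the last limit remains to be proved. Let $\varphi(t,x,p)\ge0$ be bounded and compactly supported. Put
$$I_k=\int\frac{\varphi\, G_k}{1+\rho}=\lim_n\int\frac{\varphi\,\beta_k'(f_n)\,\Theta_nf_n'f_{n*}'}{1+\rho_n}\,dt\,dx\,d\mathfrak m,\qquad J_R=\int\frac{\varphi\,\theta_Rf'f_*'}{1+\rho}\,dt\,dx\,d\mathfrak m .$$
Then $J_R\uparrow J_\infty=\int\varphi\, Q^+(f)/(1+\rho)$.

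Split the integral defining $I_k$ using $1=\theta_R+(1-\theta_R)$. As in (4.5), the second part is at most
$$C\Lambda k\int(1-\theta_R)f_{n*}\,d\mathfrak n+C/\log\Lambda.$$
By (4.9) and $\beta_k'\le1$, the first part has upper limit at most $J_R$. Let $R\to\infty$, using (4.4), and then let $\Lambda\to\infty$. This gives $I_k\le J_\infty$.

Conversely, $\beta_k'(f_n)\to1$ in measure as $k\to\infty$, uniformly in $n$. The equi-integrability in (4.9) then gives $\lim_kI_k\ge J_R$ for every $R$. Thus $I_k\uparrow J_\infty$ for every $\varphi$, which proves (4.10). By (4.8), $Q^+(f)/(1+f)$ is locally integrable.

### Step 6. Renormalization

First suppose that $\beta'$ has compact support. The function $u_k$ is bounded and $F$ satisfies (1.4), so Theorem 2 applies to (4.7). For $p\in\mathcal P$ it gives
$$D\beta(u_k)=\beta'(u_k)\big(G_k-w_k\nu[f]\big),\qquad \beta(u_k)|_{t=0}=\beta(\beta_k(f_0)).$$
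By (4.8) and $w_k\le u_k$, the right side is bounded by $C(\nu[f]+\bar d)$, independently of $k$. Dominated convergence and (4.10) give (1.2) on $\mathcal P$.

Next, the inequalities
$$|y-z|\le(\sqrt y-\sqrt z)^2+2\sqrt z\,|\sqrt y-\sqrt z|,\qquad (\sqrt y-\sqrt z)^2\le\ell(y,z)$$
imply
$$\frac{|Q(f)|}{\sqrt{1+f}}\le2d[f]+\nu[f]\in L^1_{\rm loc}.$$
Also $K\sqrt{1+f}\in L^1_{\rm loc}$. Truncating $\beta'$ and using dominated convergence extends (1.2) to every admissible $\beta$.

By Theorem 2, $u_k\in C([0,\infty);L^1_{\rm loc}(\Omega\times\mathcal P))$. The same holds for $f$, since $u_k\to f$ uniformly in time. This proves (a) and (c).

For (b), apply Steps 2–6 to the given sequence, with $\Theta_n=1$ and no mollifier. The only change is that $u_k(0)$ is now the weak limit of $\beta_k(f_0^n)$. By the entropy bound on the data, it increases to the weak limit of $f_0^n$ as $k\to\infty$. ∎

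## 5. Proof of Theorem 4

As in Depauw's example [De], we use a sequence of increasingly fine stages. Here each stage is a short random light pulse. A particle faster than light can resonate with some of the plane waves in each pulse, and the resulting kicks separate arbitrarily close particles.

Write $\bar x=(x_1,x_2)$ and $\bar v=(v_1,v_2)$. After a rotation, $V$ contains a closed ball $V_1=\bar B(v^*,5r)$ on which $|\bar v|>1$ and $v_3\ne0$.

**The field.** For a scalar function $A(t,\bar x)$, set $E=-\partial_tA\,e_3$ and $B=\nabla\times(Ae_3)$. This solves Maxwell's equations with zero charge and current $j=(\partial_t^2-\Delta)A\,e_3$. The equations of motion are
$$\dot{\bar x}=\bar v,\qquad \dot{\bar v}=v_3\nabla A,\qquad \tfrac{d}{dt}(v_3+A)=0.\tag{5.1}$$

Choose an even function $0\le\chi\in C_c^\infty(-1,1)$ of integral $1$. Take its support so small that the real function $\hat\chi(\theta)=\int\chi(s)e^{is\theta}ds$ is at least $1/2$ for $|\theta|\le\pi\max_{V_1}|\bar v|$.

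Let $n_0$ be large. For $n\ge n_0$, write $L=2^n$, and let $\omega_1,\dots,\omega_{L^4}$ be equally spaced unit vectors in $\mathbb R^2$. Define $A=\sum_{n\ge n_0}A_n$, where
$$A_n=L^{-23}\chi\big(L^{16}(t-s_n)\big)\sum_{l=1}^{L^4}\operatorname{Re}\Big(\gamma_{n,l}\,e^{iL^{20}(\omega_l\cdot\bar x-(t-s_n))}\Big).$$
The $\gamma_{n,l}$ are standard complex Gaussians. The time $s_n$ is uniform in the middle third of $I_n=[\frac1{n+1},\frac1n]$. All these variables are independent. The pulse $A_n$ is supported in the interior of $I_n$.

Let $F_n$ and $j_n$ be the field and current of $A_n$. Independence gives
$$\mathbb E\sup_t\|F_n(t)\|^2_{L^2(B_R)}\le C_RL^{-2}.$$
Each plane wave solves the wave equation. Hence, given $s_n$, the current $j_n(t,x)$ is Gaussian with standard deviation at most $CL^{-23+16+20+2}=CL^{15}$. The pulse lasts at most $2L^{-16}$, so
$$\mathbb E\int_{\mathbb R}\int_{B_R}|j_n|^q\le C_RL^{15q-16}.$$
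Both bounds are summable in $n$ when $q<16/15$. Thus, almost surely, $F$ is a Maxwell field on $\mathbb R\times\mathbb R^3$ with the stated integrability. It is smooth for $t>0$ and vanishes for $t\le0$.

**One pulse.** Let $\mathcal G$ be the event that $\sum_l|\gamma_{n,l}|\le L^5$ for all $n\ge n_0$. By Markov's inequality, $\mathbb P(\mathcal G)\ge1-C2^{-n_0}$. On $\mathcal G$,
$$|A_n|\le CL^{-18},\qquad|\nabla A_n|\le CL^2,\qquad|\nabla^2A_n|\le CL^{22}.$$
Consider a particle entering pulse $n$ with velocity $v\in V_1$. Let $\bar x$ be the position it would have at time $s_n$ under free motion. By (5.1), during the pulse its velocity changes by $O(L^{-14})$, and its position deviates from free motion by $O(L^{-30})$. We take $n_0$ so large that the total velocity change over all pulses is at most $r$, in either time direction.

After the pulse, $v_3$ returns to its previous value. Replacing the true trajectory by the free one in (5.1) makes an error of order $L^{-16}(L^{22}L^{-30}+L^{-18}L^2)$. So $\bar v$ changes by $\Xi_n(\bar x,v)+O(L^{-24})$, where
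$$\Xi_n(\bar x,v)=L^{-19}v_3\sum_l\omega_l\,\hat\chi\big(L^4(\omega_l\cdot\bar v-1)\big)\operatorname{Re}\big(i\gamma_{n,l}e^{iL^{20}\omega_l\cdot\bar x}\big).\tag{5.2}$$

**Two particles.** Put $\delta_n=2^{-39n/2}$. Fix two states at time $1/(n+1)$, with velocities $v,v'\in V_1$ such that $v_3=v_3'$ and $|\bar v-\bar v'|\ge\delta_{n+1}$. We claim that
$$\mathbb P\Big(\big|\bar v-\bar v'+\Xi_n(\bar x,v)-\Xi_n(\bar x',v')\big|\le2\delta_n\Big)\le CL^{-1/4}.\tag{5.3}$$

Since $|\bar v|>1$, there are two unit vectors $\omega$ with $\omega\cdot\bar v=1$. They are linearly independent, uniformly for $v\in V_1$. Taking the grid direction nearest to a suitable one of them, we find $l$ such that
$$L^4|\omega_l\cdot\bar v-1|\le\pi|\bar v|,\qquad |\omega_l\cdot(\bar v-\bar v')|\ge c\,\delta_{n+1}.$$
The phase $\phi=L^{20}\omega_l\cdot(\bar x-\bar x')$ is affine in $s_n$. It ranges over an interval of length at least $cL^{1/2}n^{-2}\ge\pi$. Hence $|\sin\phi|\ge L^{-1/4}$, except with probability at most $CL^{-1/4}$.

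Fix such an $s_n$. In $\omega_l\cdot(\Xi_n(\bar x,v)-\Xi_n(\bar x',v'))$, the variable $\gamma_{n,l}$ appears only in a term $\operatorname{Re}(\zeta\gamma_{n,l})$. Since $\hat\chi$ is real,
$$|\zeta|\ge\tfrac12L^{-19}|v_3|\,|\sin\phi|\ge cL^{-19-1/4}.$$
Condition on the other Gaussians. The probability in (5.3) is then at most $C\delta_n/|\zeta|\le CL^{-1/4}$. This proves (5.3).

Now let $N>n_0$ and $z\in S:=B_1\times B(v^*,r)$. Start two particles at time $1/N$, from $z$ and from $z+\delta_N\mathbf e$, where $\mathbf e$ is the unit vector in the $v_1$ direction. On $\mathcal G$, their velocities stay in $\bar B(v^*,3r)$.

Their states at time $1/(n+1)$ are independent of pulse $n$, and the error $O(L^{-24})$ is much smaller than $\delta_n$. We may therefore apply (5.3) successively for $n=N-1,\dots,n_0$. Put $t_0=1/n_0$. If $n_0$ is large, then uniformly in $N$ and $z$,
$$\mathbb P\big(\mathcal G\text{ holds and }|\bar v-\bar v'|(t_0)\ge\delta_{n_0}\big)\ge1-C\sum_{n\ge n_0}2^{-n/4}\ge\tfrac12.\tag{5.4}$$

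**Loss of the $L^2$ norm.** Choose $\varphi\in C_c^\infty(\mathbb R^3\times B(v^*,4r);\mathbb R^2)$ equal to $\bar v$ on $B_R\times\bar B(v^*,3r)$. Here $R$ is large enough to contain the positions of the particles above.

Let $u$ be the classical solution of $Du=0$ on $0<t\le t_0$ with $u(t_0)=\varphi$. On $\mathcal G$, it is supported in a fixed compact subset of $\mathbb R^3\times V$. The random variables
$$X_N=1_{\mathcal G}\int_S\big|u(1/N,z+\delta_N\mathbf e)-u(1/N,z)\big|\,dz$$
are uniformly bounded. By (5.4), $\mathbb EX_N\ge\frac12\delta_{n_0}|S|$. By the reverse Fatou lemma, $\limsup X_N>0$ with positive probability. Fix such a realization for which $F$ also has the stated integrability.

Since $\delta_N\to0$, the sequence $u(1/N)$ is not precompact in $L^2$. On the other hand, the equation shows that $u(t)$ has a weak limit $u^0$ as $t\downarrow0$. As $\|u(t)\|_2=\|\varphi\|_2$ for $t>0$, it follows that $\|u^0\|_2<\|\varphi\|_2$.

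Extend $u$ to $t<0$ by free transport of $u^0$. This gives a weak solution across $t=0$. Finally, set
$$\tilde u(t,x,v)=u(t_0-t,-x,v),\qquad \tilde F(t,x)=-F(t_0-t,-x).$$
Then $\tilde F$ is a Maxwell field with the same integrability, and $\tilde u$ solves its Vlasov equation with a smooth initial datum. The $L^2$ norm of at least one component of $\tilde u$ jumps down at time $t_0$. ∎
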